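\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\newtheorem{mainthm}{Theorem}
\def\T{\mathbb{T}}
\def\p{\partial}
\def\ls{\lesssim}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\ep{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Cusp formation and large-data dynamics of plane viscous drops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a two-dimensional drop of Stokes fluid driven by surface tension, which may be modified by an insoluble surfactant. No smallness is assumed. We prove that the conformal parametrization of the drop stays uniformly analytic up to the end of its lifespan, so that the only possible singularities are self-contact and cusps. Every global solution converges exponentially to a disk with uniform surfactant. When the surface tension is bounded below, cusps of the generic order $3/2$ cannot form. Cusps of order $5/2$ can: we construct an embedded analytic drop, with constant surface tension and no forcing, whose curvature blows up in finite time. Thus surface tension does not prevent cusp formation in slow viscous flow.
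\end{abstract}

\maketitle

\section{Introduction}

\subsection{Capillary Stokes flows}

A drop of very viscous liquid, left to itself, moves so as to shorten its boundary. In two dimensions this is the standard model of viscous sintering, and Hopper \cite{Hop} and Richardson \cite{Ric} found large families of exact solutions by conformal mapping. Local well-posedness, smoothing, and the stability of the disk are known: see Prokert \cite{Pro}, G\"unther--Prokert \cite{GP}, Friedman--Reitich \cite{FR}, Escher--Prokert \cite{EP}, and Matioc--Prokert \cite{MP}. For free surfaces carrying surfactant, well-posedness has been proved locally in time or near equilibrium \cite{BPS,KT,TW}.

Far from equilibrium, the basic question is whether surface tension keeps the boundary smooth. Joseph--Nelson--Renardy--Renardy \cite{JNRR} observed apparent cusps in slow viscous flows. Jeong--Moffatt \cite{JM} showed in a steady example that the tip is in fact rounded, with an exponentially small radius. In the unsteady exact solutions of Howison--Richardson \cite{HR} and Tanveer--Vasconcelos \cite{TV}, cusps that occur at zero surface tension are likewise removed by positive surface tension. Siegel \cite{Sie} reported true cusps in computations of bubbles in an imposed flow, where surfactant lowers the tension at the tip. The splash singularities proved for viscous free surfaces \cite{CCFGG,CS} are self-intersections of a boundary that stays regular.

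To our knowledge three questions have remained open. Can the curvature of a drop blow up at constant positive surface tension? Which singularities are possible for general data? Must a solution that avoids them tend to a disk? This paper answers all three.

\subsection{Formulation of equations}

We identify $\mathbb{R}^2$ with $\mathbb{C}$. The fluid has unit viscosity and fills the interior $\Omega(t)$ of a smooth Jordan curve $\Gamma(t)$. This curve has arclength $s$, outer normal $\nu$, tangent $\tau=i\nu$, and normal velocity $V$, and it carries surfactant with concentration $c\ge0$. The velocity $u$ and pressure $p$ obey
\begin{equation}\label{drop}
\begin{cases}
-\Delta u+\nabla p=0,\quad \operatorname{div}u=0 &\text{in }\Omega(t),\\
(\mathbb{D}u-pI)\nu=\p_s(\sigma(c)\tau) &\text{on }\Gamma(t),\\
V=u\cdot\nu &\text{on }\Gamma(t),\\
D_tc+c\,\tau\cdot\p_su=\gamma\,\p_s^2c &\text{on }\Gamma(t).
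\end{cases}
\end{equation}
Here $\mathbb{D}u=\nabla u+\nabla u^T$, $D_t$ is the material derivative, and $\gamma>0$. We assume that
\[
\sigma\in C^\infty([0,\infty)),\qquad \sigma>0,\qquad \sigma'<0,\qquad \sigma'\text{ is bounded}.
\]
The case $c\equiv0$ is the classical problem with constant surface tension.

By a solution we mean one that is smooth in space and time on an interval $[0,T)$. A time-dependent rigid motion maps solutions to solutions, and we identify solutions that are related in this way.

\subsection{Energy-dissipation structure, equilibria, and conservation laws}

The area of the drop is conserved, and after a rescaling we take it to be $\pi$. The quantity $\bar c=\frac1{2\pi}\int_\Gamma c\,ds$ is conserved as well. The unit disk with $c=\bar c$ is an equilibrium.

Testing the Stokes equations with $u$ gives $\frac12\int_\Omega|\mathbb{D}u|^2=-\int_\Gamma\sigma(c)\,\tau\cdot\p_su\,ds$. The right side is an exchange of energy between the fluid and the surfactant. Kim--Tice \cite{KT} cancel it with a convex entropy adapted to $\sigma$. For $\bar c>0$ this entropy is
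\[
\xi(x)=\sigma(x)-x\int_{\bar c}^x\frac{\sigma'(z)}z\,dz .
\]
It satisfies $\xi-x\xi'=\sigma$ and $\xi''=-\sigma'/x>0$, and its minimum is $\xi(\bar c)=\sigma(\bar c)$. By the strong maximum principle $c>0$ for $t>0$. The last equation in \eqref{drop} gives
\[
\frac d{dt}\int_\Gamma\xi(c)\,ds=\int_\Gamma\big[(\xi-c\xi')\,\tau\cdot\p_su-\gamma\xi''|\p_sc|^2\big]ds,
\]
and therefore
\begin{equation}\label{entropy}
\frac d{dt}\int_\Gamma\xi(c)\,ds+\frac12\int_\Omega|\mathbb{D}u|^2+\gamma\int_\Gamma\xi''(c)|\p_sc|^2ds=0.
\end{equation}

\subsection{Reformulation}\label{sec_reform}

Let $B$ be the unit disk and $\T=\{\zeta=e^{i\theta}\}$ its boundary. Integrals over $B$ and $\T$ are always taken with respect to normalized area and normalized arclength. Let $\cA$ be the class of functions holomorphic in $B$ and smooth on $\bar B$. For a power series $q=\sum q_k\zeta^k$ we put $\|q\|_R=\sum|q_k|R^k$.

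Let $f(\cdot,t):B\to\Omega(t)$ be conformal, and write $g=f'$. On $\T$ we define $m=(c\circ f)|g|$ and $a=\sigma(c\circ f)/|g|$. We then set
\[
G(\zeta,t)=\frac12\int_{\eta\in\T}\frac{\eta+\zeta}{\eta-\zeta}\,a(\eta,t),
\]
so that $\re G=a/2$ on $\T$. In Proposition \ref{prop_equiv} we show that one can arrange $f(0,t)=0$, $g(0,t)>0$, and
\begin{align}
\frac d{dt}\int_Bh|g|^2&=-\int_B\zeta Gh'|g|^2\qquad\text{for all }h\in\cA,\label{mom}\\
\p_tm&=\p_\theta(m\im G)+\gamma\,\p_\theta\big(|g|^{-1}\p_\theta(m/|g|)\big).\label{surf}
\end{align}
We call such an $f$ \emph{normalized}.

Suppose that a map $f$ is holomorphic near $\bar B$ and univalent in $B$, and that $g(\zeta_*)=0$ for some $\zeta_*\in\T$. By univalence this zero is simple, and
\[
f(\zeta_*e^{i\theta})-f(\zeta_*)=-\tfrac12\zeta_*^2g'(\zeta_*)\big(\theta^2+\tfrac i3\beta\theta^3+O(\theta^4)\big),\qquad \beta=3+\frac{\zeta_*g''(\zeta_*)}{g'(\zeta_*)}.
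\]
So the image has an inward cusp. A small real $\theta$ has the same image as a point $-\theta-\frac i3\beta\theta^2+O(\theta^3)$, and hence univalence forces $\re\beta\ge0$. If $\re\beta>0$ the cusp is \emph{ordinary}, and its width at distance $d$ from the tip is of order $d^{3/2}$. If $\re\beta=0$ it is \emph{degenerate}, and its width is $O(d^{5/2})$.

\section{Main results and discussion}

\subsection{Main results}

We begin with the local theory.

\begin{mainthm}[Proved in Appendix \ref{app}]\label{thm_local}
Let $\Gamma(0)$ be a real-analytic Jordan curve and let $c(\cdot,0)\ge0$ be smooth. Then \eqref{drop} has a unique solution on a maximal interval $[0,T)$.
\end{mainthm}

The next theorem classifies the singularities. It applies to every smooth solution, and it shows in particular that $\Gamma(t)$ is analytic for $t>0$.

\begin{mainthm}[Proved in Section \ref{sec_proofs}]\label{thm_class}
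Let $f$ be the normalized map of a solution with maximal interval $[0,T)$, and let $0<t_0<T$. There is $R>1$ such that $\sup_{t_0\le t<T}\|f(t)\|_R<\infty$. If $T<\infty$, then $f(t)$ converges in $\|\cdot\|_R$ as $t\to T$ to a map $f_T$ that is univalent in $B$, and at least one of the following holds.
\begin{enumerate}
\item Self-contact: $f_T$ is not injective on $\T$.
\item Cusp: $f_T'$ has a zero on $\T$.
\end{enumerate}
If there is no cusp, then the curvature and $c$ stay bounded, with all their arclength derivatives. If $\sigma(c)$ is bounded below by a positive constant along the solution, then every cusp is degenerate.
\end{mainthm}

Solutions that escape these two events return to equilibrium.

\begin{mainthm}[Proved in Section \ref{sec_proofs}]\label{thm_decay}
In the setting of Theorem \ref{thm_class}, suppose that $T=\infty$. Then for each $k$ there are $C,\lambda>0$ such that
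\[
\|f(t)-\zeta\|_R+\|c\circ f-\bar c\|_{H^k(\T)}\le Ce^{-\lambda t}\qquad\text{for }t\ge t_0.
\]
Moreover, for each $R_1>1$ there is $\delta>0$, depending only on $R_1$, such that $\|f(\cdot,0)-\zeta\|_{R_1}\le\delta$ implies $T=\infty$, for all $\sigma$, $\gamma$ and $c(\cdot,0)$.
\end{mainthm}

Our last result shows that both alternatives in Theorem \ref{thm_class} occur, each without the other.

\begin{mainthm}[Proved in Section \ref{sec_proofs}]\label{thm_cusp}
Let the surface tension be a positive constant. There is a solution on a finite interval $[0,T)$ such that each $\Gamma(t)$ is a real-analytic Jordan curve, and $\Gamma(t)$ converges as $t\to T$ to a Jordan curve with exactly one cusp, of order $5/2$. The curvature at the tip is asymptotic to $-C(T-t)^{-2}$ for some $C>0$. There are also solutions that end in self-contact with bounded curvature.
\end{mainthm}

\begin{remark}
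The exclusion of ordinary cusps explains the rounding seen in \cite{JM,HR,TV}, and Theorem \ref{thm_cusp} shows that it does not extend to all cusps. We do not claim that the blow-up is stable, and we do not characterize the set of all data that give global solutions.
\end{remark}

\subsection{Summary of methods and plan of paper}

For the decay of the surfactant we use the mechanism of \cite{KT} behind \eqref{entropy}: one chooses a functional whose production by the moving surface cancels its exchange with the fluid. In \cite{KT} the resulting dissipation is shown to be coercive by using smallness. Here we use a similar cancellation, in the moment equations, to control the geometry without smallness.

\textbf{Cancellation for the moments:} When $\int_Bh|g|^2$ is differentiated, a boundary integral weighted by $\sigma$ cancels against the pressure, and \eqref{mom} remains. For constant $\sigma$ these are the equations of Hopper and Richardson \cite{Hop,Ric}; see also \cite{CHK}. We read them as transport of the moments by a Loewner flow, which contracts the disk for any positive surface tension. This is done in Section \ref{sec_eq}.

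\textbf{Recovering the shape:} In Section \ref{sec_mom} we use the convex entropy $\int_B|g|^2\log|g|$ to bound $|g|$ from below inside $B$. The map $f$ is then recovered from its moments, with bounds that do not degenerate near a cusp. Section \ref{sec_apriori} contains the resulting a priori estimates. With these in hand the dissipation in \eqref{entropy} yields decay for large data.

\textbf{Cusp formation:} At a degenerate cusp, the rate at which the tip opens is the integral of $\sigma$ against a weight function, as in Bueckner's method in fracture mechanics \cite{Bue}. In Section \ref{sec_cusp} we corrugate the boundary away from the tip in such a way that its effective surface tension becomes \emph{negative}. The cusp then closes. The main results are proved in Section \ref{sec_proofs}.

\subsection{Definitions and terminology}

We write $X\ls Y$ for $X\le CY$, and $X\simeq Y$ if also $Y\ls X$. Primes denote complex derivatives. For power series $q,r$ we set
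\[
(q,r)_\T=\sum q_k\bar r_k,\qquad (q,r)_B=\sum\frac{q_k\bar r_k}{k+1},\qquad \cT_qr=\sum_{k\ge0}\Big(\sum_{j\ge0}\bar q_jr_{k+j}\Big)\zeta^k .
\]
On $\cA$ the first two are the inner products of $L^2(\T)$ and $L^2(B)$, and $\cT_qr=P(\bar qr)$, where $P$ projects onto nonnegative frequencies. We have $(h,\cT_qr)_\T=(hq,r)_\T$ and $\cT_q\cT_r=\cT_{qr}$, as well as
\begin{equation}\label{basic}
\|\cT_qr\|_R\le\|q\|_{1/R}\|r\|_R,\qquad |(h,r)_\T|\le\|r\|_R\max_{|\zeta|\le1/R}|h|.
\end{equation}
Given $f$ with $f(0)=0$, we put $F=f/\zeta$ and define its \emph{moments} by $M=\cT_gF$. Then $(h,M)_\T=\int_Bh|g|^2$. The linearization of $f\mapsto M$ is
\[
L_f\varphi=\cT_g(\varphi/\zeta)+\cT_{\varphi'}F=P\big[\bar\zeta(\varphi\bar g+f\overline{\varphi'})\big],\qquad\varphi(0)=0,
\]
and it satisfies
\begin{equation}\label{Lform}
(h,L_f\varphi)_\T=(hg,\varphi')_B+(h\varphi',g)_B=2\int_Bh\re(\varphi'\bar g).
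\end{equation}
In this notation \eqref{mom} reads $L_f\p_tf=N_f[G]$, where $N_f[G]_k=-k\sum_j\bar G_jM_{k+j}$.

\section{Evolution equations}\label{sec_eq}

\subsection{Conformal form}

The following lemma is a form of the classical Goursat representation.

\begin{lem}\label{lem_goursat}
Let $(u,p)$ solve the first two lines of \eqref{drop} at a fixed time. There is a holomorphic function $\phi$ on $\Omega$, smooth up to $\Gamma$, such that $p=-2\re\phi'$ in $\Omega$ and $u=\phi+\frac\sigma2\nu$ on $\Gamma$. For every holomorphic $H$ that is smooth up to $\Gamma$,
\begin{equation}\label{press}
\int_\Omega pH\,dx=\frac12\int_\Gamma\sigma H\,ds.
\end{equation}
\end{lem}

\begin{proof}
The Stokes equation reads $\p_{\bar z}(2\p_zu-p)=0$, and $\p_zu$ is imaginary because $\operatorname{div}u=0$. Hence there is a holomorphic $\phi$ with $\phi'=\p_zu-p/2$, and $\re\phi'=-p/2$. Since $(\mathbb{D}u)\nu=2\bar\nu\,\p_{\bar z}u$, on $\Gamma$ we have
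\[
\p_s(u-\phi)=\tfrac p2\tau+\bar\tau\,\p_{\bar z}u=-\tfrac i2(\mathbb{D}u-pI)\nu=\tfrac12\p_s(\sigma\nu).
\]
Adding a constant to $\phi$ gives the boundary identity. To obtain \eqref{press}, integrate $\p_{\bar z}\big(H\,\overline{(u-\phi)}\big)=Hp/2$ over $\Omega$.
\end{proof}

We also need the identity
\begin{equation}\label{LG}
L_f(\zeta gG)=P(|g|^2a)+N_f[G],
\end{equation}
valid whenever $g,G\in\cA$ and $\re G=a/2$ on $\T$. Indeed, $(q,(\zeta r)')_B=(q,r)_\T=((\zeta q)',r)_B$. So the two terms in \eqref{Lform} equal $\int_\T h|g|^2\bar G$ and $\int_\T h|g|^2G-\int_B\zeta Gh'|g|^2$.

\begin{prop}\label{prop_equiv}
After a rigid motion, every solution of \eqref{drop} has a normalized map $f$, and
\begin{equation}\label{ft}
\p_tf=\phi\circ f+\zeta gG,\qquad L_f(\phi\circ f)=-P(|g|^2a).
\end{equation}
Conversely, let $(f,m)$ be a smooth solution of \eqref{mom}--\eqref{surf}, with $f(0,t)=0$, such that $f(\cdot,t)$ is injective and $g\ne0$ on $\bar B$. Then $(f,m)$ defines a solution of \eqref{drop}.
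\end{prop}

\begin{proof}
Let $z_0(t)$ solve $\dot z_0=\phi(z_0,t)$ with any $z_0(0)\in\Omega(0)$. It cannot reach $\Gamma(t)$, since $\phi\cdot\nu<V$. Choose a smooth family of conformal maps with $f(0,t)=z_0(t)$. The function $(\p_tf-\phi\circ f)/(\zeta g)$ is holomorphic in $B$, and by Lemma \ref{lem_goursat} its real part on $\T$ is $a/2$. After a time-dependent rotation of $\zeta$ it is real at the origin, so it equals $G$. A rigid motion now gives $f(0,t)=0$ and $g(0,t)>0$. This motion changes $u$ and $\phi$ by the same rigid field, so the first identity in \eqref{ft} persists.

The second identity is \eqref{press}, rewritten by means of \eqref{Lform}. On adding it to \eqref{LG} the terms $P(|g|^2a)$ cancel, and we obtain \eqref{mom}. On $\T$ we have $u=\phi\circ f+\zeta g\re G$, so material points move according to $\dot\theta=-\im G$. Since $m\,d\theta=c\,ds$, equation \eqref{surf} follows.

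For the converse put $\phi=(\p_tf-\zeta gG)\circ f^{-1}$. The Stokes problem in $\Omega(t)=f(B,t)$ is solvable, because the load $\p_s(\sigma\tau)$ has no net force or torque. By \eqref{mom} and \eqref{LG}, the harmonic function $-2\re\phi'$ satisfies \eqref{press}, so it equals the pressure. Hence $\phi$ differs from the function in Lemma \ref{lem_goursat} by a rigid field, which we absorb into $u$. The last two equations in \eqref{drop} follow by reversing the steps above.
\end{proof}

\subsection{Transport form}

Define the Loewner flow by
\[
\p_t\Phi_t=-\Phi_t\,G(\Phi_t,t),\qquad\Phi_0(\zeta)=\zeta.
\]
Since $\re G>0$, we have $\Phi_t\in\cA$ and $|\Phi_t(\zeta)|\le|\zeta|$.

\begin{prop}\label{prop_transport}
For a normalized solution and all $h\in\cA$,
\begin{equation}\label{transport}
\int_Bh\,|g(\cdot,t)|^2=\int_B(h\circ\Phi_t)\,|g(\cdot,0)|^2 .
\end{equation}
\end{prop}

\begin{proof}
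For $0\le t'\le t$ let $h_{t'}$ be the composition of $h$ with the flow from time $t'$ to time $t$. Then $\p_{t'}h_{t'}=\zeta G(\cdot,t')h_{t'}'$. By \eqref{mom}, the integral $\int_Bh_{t'}|g(\cdot,t')|^2$ does not depend on $t'$.
\end{proof}

\section{Estimates for the moment map}\label{sec_mom}

In this section $f\in\cA$, $f(0)=0$, $g(0)>0$, and $g$ has no zero in $\bar B$. No constant depends on $\min_\T|g|$. Since $1/g\in\cA$, we can invert $M=\cT_gF$ to get
\begin{equation}\label{invert}
F=\cT_{1/g}M.
\end{equation}

\subsection{Nonlinear estimate}

\begin{lem}\label{lem_compact}
Let $r\le r_0<1/R<r_1<1$. Suppose that there is a probability measure $\mu$, supported in $\{|\zeta|\le r\}$, with $\int_Bh|g|^2=\int h\,d\mu$ for all $h\in\cA$. Then, with $C=C(r_0,R,r_1)$,
\[
|g|\ge1/C\ \text{ on }\{|\zeta|\le r_1\},\qquad\|f-\zeta\|_R\le Cr.
\]
\end{lem}

\begin{proof}
Since $\int_B|g|^2=1$, we have $|g(\zeta)|\le(1-|\zeta|^2)^{-1}$. Take $h=\log g$ and use $x\log x\ge x-1$ to get
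\[
\int\log|g|\,d\mu=\frac12\int_B|g|^2\log|g|^2\ge0 .
\]
Thus $|g|\ge1$ at some point of $\{|\zeta|\le r_0\}$. On the disk of radius $(1+r_1)/2$ the harmonic function $\log|g|$ is bounded above, so Harnack's inequality gives the lower bound.

Next, $|M_k|\le r^k$. Hence \eqref{invert} gives $|F_k|\le r^k\|1/g\|_{r_0}\le Cr^k$. Finally $\sum(k+1)|F_k|^2=1$ and $F_0>0$, so $|F_0-1|\le Cr^2$.
\end{proof}

\subsection{Linear estimate}

\begin{lem}\label{lem_linear}
Let $1/R<r_1<1$. Suppose that $\|f\|_R\le C_0$ and that $|g|\ge1/C_0$ on $\{|\zeta|\le r_1\}$. Then every $\varphi\in\cA$ with $\varphi(0)=0$ satisfies
\[
\|\varphi\|_R\le C(R,r_1,C_0)\big(\|L_f\varphi\|_R+|\im\varphi'(0)|\big).
\]
\end{lem}

\begin{proof}
Let $Y$ be the quantity in parentheses. Put $h=\varphi'/g$ and fix $r_2\in(1/R,r_1)$. By \eqref{Lform} and \eqref{basic},
\[
2\int_B(\re h)^2|g|^2\le Y\max_{|\zeta|\le r_2}|h|.
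\]
Interior estimates for harmonic functions bound $\max_{|\zeta|\le r_2}|h|^2$ by a multiple of the left side plus $|\im h(0)|^2$. Hence $\max_{|\zeta|\le r_2}|h|\ls Y$, and so $\|\varphi'\|_{1/R}\ls Y$. We conclude by applying \eqref{basic} to the formula $\varphi/\zeta=\cT_{1/g}(L_f\varphi-\cT_{\varphi'}F)$.
\end{proof}

\section{A priori estimates}\label{sec_apriori}

In this section we fix a normalized solution on $[0,T)$ and a time $t_0\in(0,T)$. Constants may depend on the solution restricted to $[0,t_0]$.

\subsection{Estimates of the shape}

\begin{thm}\label{thm_shape}
There are $R>1$ and $C,\lambda>0$ such that, for $t_0\le t<T$,
\[
\|f-\zeta\|_R\le C\exp\Big(-\lambda\int_{t_0}^tG(0,t')\,dt'\Big),\qquad G(0,t)\ge\lambda,\qquad\|\p_tf\|_R\le CG(0,t).
\]
If $T<\infty$, then $\int_{t_0}^TG(0,t)\,dt<\infty$.
\end{thm}

\begin{proof}
On $\bar B\times[0,t_0]$ the function $\re G$ has a positive minimum, so $r_0=\max|\Phi_{t_0}|<1$. Fix $R\in(1,1/r_0)$. For $t\ge t_0$, Harnack's inequality gives
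\[
\p_t\log|\Phi_t|\le-\frac{1-r_0}{1+r_0}\,G(0,t).
\]
By \eqref{transport}, Lemma \ref{lem_compact} applies with $r=\max|\Phi_t|$ and with $\mu$ the image of $|g(\cdot,0)|^2$ under $\Phi_t$. This gives the first estimate.

In particular $|g|\le C$, so $G(0,t)\gtrsim\int_\Gamma\sigma(c)\,ds$. The curve $\Gamma$ has length at least $2\pi$, and the set $\{c>2\bar c\}$ has length at most $\pi$. Hence $\int_\Gamma\sigma(c)\,ds\ge\pi\sigma(2\bar c)$, which gives the second estimate.

On the support of $\mu$ we have $|G|\ls G(0,t)$, so \eqref{mom} gives $|\p_tM_k|\ls kr_0^kG(0,t)$. The third estimate now follows from Lemmas \ref{lem_compact} and \ref{lem_linear}.

Finally, suppose that the integral of $G(0,t)$ diverges. Then $g\to1$ uniformly as $t\to T$. Since $\sigma\le\sigma(0)$, the function $G(0,t)$ is then bounded, and this forces $T=\infty$.
\end{proof}

\subsection{Estimates of the surfactant}

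\begin{lem}\label{lem_surf}
Suppose that $w=|g|$ is bounded below on $\T\times[t_0,T)$. Then $m$ is bounded in $H^k(\T)$ on $[t_0,T)$ for every $k$, even if $T=\infty$.
\end{lem}

\begin{proof}
By Theorem \ref{thm_shape}, $w$ and $1/w$ are bounded in every $C^k(\T)$. Write \eqref{surf} as $\p_tm=\p_\theta(\gamma w^{-2}\p_\theta m+Wm)$, where $W=\im G-\gamma w^{-3}\p_\theta w$. For some $\lambda>0$,
\[
\frac d{dt}\|\p_\theta^km\|_{L^2}^2+\lambda\|\p_\theta^{k+1}m\|_{L^2}^2\ls\|Wm\|_{H^k}^2+\|m\|_{H^k}^2 .
\]
The function $2\im G$ is the conjugate function of $\sigma(m/w)/w$. Since $\sigma$ and $\sigma'$ are bounded, $\|W\|_{L^4}\ls1$ and $\|W\|_{H^1}\ls1+\|m\|_{H^1}$. Also $\|m\|_{L^1}$ is constant.

We argue by induction on $k$, using the Gagliardo--Nirenberg and Moser inequalities and the bounds already obtained:
\begin{align*}
k=0:&\quad\|Wm\|_{L^2}\ls\|m\|_{L^4}\ls\|m\|_{H^1}^{1/2},\\
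k=1:&\quad\|Wm\|_{H^1}\ls\|W\|_{H^1}\|m\|_{L^\infty}+\|m\|_{W^{1,4}}\ls1+\|m\|_{H^2}^{3/4},\\
k\ge2:&\quad\|Wm\|_{H^k}\ls1+\|m\|_{H^k}\ls1+\|m\|_{H^{k+1}}^{k/(k+1)}.
\end{align*}
In each case the right side of the differential inequality is subquadratic in $\|m\|_{H^{k+1}}$. After absorbing it we obtain $y'+\lambda'y\le C$ for $y=\|\p_\theta^km\|_{L^2}^2$ and some $\lambda'>0$.
\end{proof}

\subsection{Exclusion of ordinary cusps}

If $T<\infty$, Theorem \ref{thm_shape} shows that $f(t)$ has a limit $f_T$ in $\|\cdot\|_R$. The limit is not constant, so it is univalent in $B$ by Hurwitz's theorem.

\begin{prop}\label{prop_ordinary}
If $T<\infty$ and $\sigma(c)$ is bounded below by a positive constant, then $f_T$ has no ordinary cusp.
\end{prop}

\begin{proof}
\emph{Step 1: Splitting the velocity.} Let $E=\zeta P(ga)$, and write $\p_tf=Z+S$ with $Z=\zeta gG-E$ and $S=\phi\circ f+E$. We have $\cT_g(E/\zeta)=P(|g|^2a)$, so \eqref{ft} gives $L_fS=\cT_{E'}F$. Moreover $\im S'(0)=\im E'(0)$. Since $|g|a\le\sigma(0)$, the norm $\|E'\|_{1/R}$ is bounded. By Lemma \ref{lem_linear}, $\|S\|_R\le C$. The other part is
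\[
Z(\zeta)=\frac\zeta2\int_{\eta\in\T}\frac{(\eta+\zeta)g(\zeta)-2\eta g(\eta)}{\eta-\zeta}\,a(\eta),
\]
and this formula remains valid for $|\zeta|<R$.

\emph{Step 2: Motion of a zero.} Suppose that $f_T$ has an ordinary cusp at $\zeta_*$. For $t$ near $T$, the function $g$ has a simple zero $\zeta_0(t)$ that tends to $\zeta_*$. Then $\ep=\log|\zeta_0|$ is positive and tends to $0$. From $\dot\zeta_0=-\p_tg(\zeta_0)/g'(\zeta_0)$ and Step 1 we get
\[
\dot\ep=\frac12\int_\T a\re J+O(1),\qquad J(\eta)=\frac{2\eta^2g(\eta)}{\zeta_0g'(\zeta_0)(\eta-\zeta_0)^2}-\frac{\eta+\zeta_0}{\eta-\zeta_0}.
\]
The singularity of $J$ is removable, with $J(\zeta_0)=3+\zeta_0g''(\zeta_0)/g'(\zeta_0)$. Also $J$ converges uniformly near $\T$ as $t\to T$. Hence, for $t$ near $T$, $\re J$ is bounded below by a positive constant on a fixed arc $I$ around $\zeta_*$. Off this arc $|\re J|\ls|g|+\ep$. It follows that
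\[
\dot\ep\ge C^{-1}\int_Ia-C-C\ep\,G(0,t).
\]
Since $a(\eta)\gtrsim|\eta-\zeta_0|^{-1}$, the first term tends to infinity. Thus $\dot\ep\ge-C\ep\,G(0,t)$ near $T$. As $G(0,t)$ is integrable, $\ep$ cannot tend to $0$, which is a contradiction.
\end{proof}

\section{A cusp that closes}\label{sec_cusp}

\subsection{Polynomial solutions and reciprocity}

Let $\cP_n$ be the space of real polynomials of degree at most $n$ that vanish at $0$. We call $f\in\cP_n$ \emph{cuspidal}, with constant $\Lambda$, if $\Lambda^{-1}|1+\zeta|\le|g|\le\Lambda|1+\zeta|$ on $\bar B$. When $f$ is a polynomial, the coefficients of $L_f\varphi$ are finite sums, so they are defined for every power series $\varphi$.

\begin{lem}\label{lem_coercive}
Let $f\in\cP_n$ be cuspidal and let $n'\ge n$. Then $L_f$ maps $\cP_{n'}$ bijectively onto the real polynomials of degree less than $n'$, and
\[
\|\varphi'\|_{L^2(B)}\le C(\Lambda)\sum_k(k+1)|(L_f\varphi)_k|\qquad\text{for }\varphi\in\cP_{n'}.
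\]
\end{lem}

\begin{proof}
Put $h=\varphi'/g$ and $H=(1+\zeta)h$, and let $\|\cdot\|$ be the norm of $L^2(B)$. Taylor expansion gives
\[
\int_Bh^2|1+\zeta|^2=\tfrac12H_0^2+H_0H_1\ge-\tfrac12H_0^2-\tfrac14H_1^2\ge-\tfrac12\|H\|^2.
\]
The integrands in \eqref{Lform} are integrable for this $h$, and $2(\re h)^2=|h|^2+\re h^2$. Hence
\[
(h,L_f\varphi)_\T=2\int_B(\re h)^2|g|^2\ge\tfrac12\Lambda^{-2}\|H\|^2 .
\]
On the other hand, $|h_k|\le\sum_{j\le k}|H_j|\le(k+1)\|H\|$. This proves the estimate, and bijectivity follows by counting dimensions.
\end{proof}

For $f\in\cP_n$ near a cuspidal polynomial, we may therefore define $v(f,\theta)\in\cP_n$ by
\[
L_fv=-\sum_kk\Big(\tfrac12M_k+\sum_{j\ge1}M_{k+j}\cos j\theta\Big)\zeta^k .
\]
It depends smoothly on $(f,\theta)$. If $a$ is even in $\theta$, then $\int_\T av$ solves $L_f\varphi=N_f[G]$. Thus \eqref{mom} is satisfied by any solution of the ordinary differential equation $\p_tf=\int_\T a\,v(f,\cdot)$. We put
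\[
\cK(f,\theta)=\p_\zeta v(f,\theta)\big|_{\zeta=-1},\qquad\text{so that}\qquad\frac d{dt}g(-1)=\int_\T a\,\cK(f,\cdot).
\]

Now let $f$ be cuspidal. Then $\cT_g\big(1/(1+\zeta)\big)=0$, because $g(-1)=0$. So $L_f(\zeta/(1+\zeta))$ is a real polynomial of degree less than $n$. By Lemma \ref{lem_coercive} there is a unique real polynomial $S$ with $S(0)=0$ such that
\[
\psi=\frac\zeta{1+\zeta}+S\qquad\text{satisfies}\qquad L_f\psi=0 .
\]
We call $\psi$ the \emph{weight function} of $f$.

\begin{lem}\label{lem_recip}
If $f$ is cuspidal, then $\cK(f,\cdot)=-\re(\psi'\bar g)$ on $\T\setminus\{-1\}$.
\end{lem}

\begin{proof}
Put $Q=\psi'/g$, and let $\varphi$ be a real polynomial with $\varphi(0)=0$. All the pairings below are finite sums. We have $\cT_g(S/\zeta)+\cT_{\psi'}F=0$, and pairing this with $\varphi'/g$ gives $(\varphi',S')_B+(Q\varphi',g)_B=0$. Since $((1+\zeta)^{-2},\varphi')_B=\varphi'(-1)$, we find
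\[
(Q,L_f\varphi)_\T=(\psi',\varphi')_B+(Q\varphi',g)_B=\varphi'(-1).
\]

Let $a$ be an even trigonometric polynomial that vanishes at $\theta=\pi$. Then $G$ is a real polynomial with $G(-1)=0$. Take $\varphi=\zeta gG-\int_\T av$. Then $\varphi'(-1)=-\int_\T a\cK$, and \eqref{LG} gives $L_f\varphi=P(|g|^2a)$. Since $Q=O(|1+\zeta|^{-3})$ and $|g|^2a=O(|1+\zeta|^4)$, we obtain
\[
-\int_\T a\cK=\int_\T Q|g|^2a=\int_\T a\re(\psi'\bar g).
\]
Both $\cK$ and $\re(\psi'\bar g)$ are even, and $a$ is arbitrary in its class, so the lemma follows.
\end{proof}

\subsection{Negative effective surface tension}

From now on we write $y=1+\cos\theta$.

\begin{prop}\label{prop_neg}
There is a cuspidal polynomial $f_*$, injective on $\bar B$, with $g_*(0)>0$ and $g_*'(-1)=2$, that has the following properties.
\begin{enumerate}
\item On $\T$ we have $\re f_*=-2-2y+O(y^2)$ and $\im f_*=y^2A(y)\sin\theta$, where $A$ is a polynomial with $A(0)>0$.
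\item The function $\cK(f_*,\cdot)/|g_*|$ is bounded on $\T$, and its integral is negative.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The base map.} We start from a cubic that is familiar from Hele-Shaw flow \cite{Hun}:
\[
f_0=5\zeta+4\zeta^2+\zeta^3,\qquad g_0=(1+\zeta)(5+3\zeta).
\]
With $x=\cos\theta$, we have $\im f_0=4y^2\sin\theta$ and $\re f_0=-2+2y(2x^2+2x-1)$. On the upper half circle, $\im f_0$ is strictly increasing in $x$ on $[-1,\frac23]$, and $\re f_0$ is strictly increasing in $x$ on $[0,1]$. Moreover $\re f_0\le-2$ on $[-1,0]$ and $\re f_0>0$ on $[\frac23,1]$. So $f_0$ is injective on the upper half circle. By symmetry it is injective on $\T$, and by the argument principle it is injective on $\bar B$.

We compute $L_{f_0}(\zeta/(1+\zeta))=2\zeta+\zeta^2$ and
\[
L_{f_0}(S_1\zeta+S_2\zeta^2+S_3\zeta^3)=(10S_1+16S_2+6S_3)+(4S_1+7S_2+8S_3)\zeta+(S_1+5S_3)\zeta^2 .
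\]
Hence the weight function and kernel of $f_0$ are
\[
\psi_0=\frac\zeta{1+\zeta}+\frac{37\zeta-16\zeta^2-19\zeta^3}{58},\qquad\cK_0=-\re(\psi_0'\bar g_0)=\frac{150}{29}\,y .
\]
Since $\cK_0\ge0$, this cusp opens. We will reverse the sign by corrugating the boundary.

\emph{Step 2: The corrugated map.} Let $\rho$ be a real polynomial, divisible by $(1+\zeta)^4$, with $|\rho|<1$ on $\bar B$. It will be chosen in Step 4, and constants may depend on it. Put $U_j=\zeta g_0\rho^j$ and
\[
f_N=f_0+\frac{\zeta^N}NU_1+\frac{\zeta^{2N}}{2N}U_2,\qquad\omega=\rho\zeta^N,\qquad\chi(\omega)=1+\omega+\omega^2 .
\]
On $\bar B$ we have
\begin{equation}\label{gN}
f_N-f_0=O\big(|1+\zeta|^5/N\big),\qquad g_N=g_0\big(\chi(\omega)+O(|1+\zeta|^3/N)\big).
\end{equation}
The function $\chi$ has no zero in $B$. So for large $N$ the polynomial $f_N$ is cuspidal, with a constant independent of $N$. It also satisfies (1), $g_N(0)>0$ and $g_N'(-1)=2$.

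We claim that $f_N$ is injective on $\T$, and hence on $\bar B$, for large $N$. If not, then along a subsequence two distinct points $e^{i(\theta_N\pm s_N/N)}$ have the same image. Since $f_0$ is injective, we may assume that they converge to a common point $\zeta_*$ and that $s_N/N\to0$.

Suppose first that $\zeta_*=-1$. Near $-1$ the function $\im f_N$ has the sign of $\sin\theta$, so both points lie on the same side of $-1$. On that side $\p_\theta f_N$ has nearly constant direction, by \eqref{gN}. This is a contradiction.

Suppose now that $\zeta_*\ne-1$. Since $f_N-f_0=O(1/N)$ and $g_0(\zeta_*)\ne0$, the numbers $s_N$ are bounded. We may assume that $s_N\to s\ge0$ and that $\omega(e^{i\theta_N})\to\omega_*\in B$. The mean of $\zeta g_N$ over the arc between the two points is zero. In the limit, either $s=0$ and $\chi(\omega_*)=0$, or $s>0$ and
\[
2s+2\omega_*\sin s+\omega_*^2\sin2s=0 .
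\]
But $|\sin2s|<2s$ and $2|\sin s|\le2s+\sin2s$. By the Schur--Cohn criterion this real quadratic has no zero in $B$. The claim follows.

\emph{Step 3: The weight function of $f_N$.} On $\T$ write $Q_0=\psi_0'/g_0=q+i\tilde q$, so that $\cK_0=-q|g_0|^2$. Put
\[
d=\tfrac12|\rho|^2,\qquad Y=-\frac{1-d}{1+d}\,q+i\tilde q,\qquad W_1=U_1Y,\qquad W_2=-U_2\bar Q_0 .
\]
The pole of $Q_0$ has order three, and each $U_j$ vanishes at $-1$ to order at least five. So $W_1$ and $W_2$ are real-analytic on $\T$, and their Fourier coefficients are real. Let $W_j^N$ be their truncations to frequencies $|k|\le N/4$, and define
\[
\psi^a=\psi_0+\frac{\zeta^N}NW_1^N+\frac{\zeta^{2N}}{2N}W_2^N .
\]
Since $L_{f_0}\psi_0=0$, we have $L_{f_N}\psi^a=P(\bar\zeta D)$, where
\[
D=\psi^a\bar g_N+f_N\overline{(\psi^a)'}-\psi_0\bar g_0-f_0\overline{\psi_0'} .
\]
In $D$ the poles of $\psi_0$ and $\psi_0'$ are multiplied by $\overline{g_N-g_0}$ and $f_N-f_0$, which cancel them. Thus $D=\sum_{|j|\le2}\zeta^{jN}D_j$, where each $D_j$ is a trigonometric polynomial of degree at most $N/4+C$. The terms with $j<0$ are annihilated by the projection.

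We measure the other terms in the norm $\sum(1+|k|)|\hat D_j(k)|$, in which the truncation errors are exponentially small. Clearly $D_0=O(N^{-1})$. Up to errors $O(N^{-2})$,
\begin{align*}
D_2&=\frac1{2N}\big(W_2\bar g_0+U_2\overline{\psi_0'}\big)=0,\\
D_1&=\frac1N\big(W_1\bar g_0+U_1\overline{\psi_0'}\big)+\frac\zeta{2N}\big(W_2\bar U_1+U_2\bar W_1\big)=\frac{\zeta\rho|g_0|^2}N\big(Y+d\bar Y+(1-d)\bar Q_0\big)=0 .
\end{align*}
Therefore $\sum(k+1)|(L_{f_N}\psi^a)_k|\ls N^{-1}$. By Lemma \ref{lem_coercive}, the weight function of $f_N$ is $\psi^a+E$, where $E\in\cP_{3N}$ and $\|E'\|_{L^2(B)}\ls N^{-1}$. Consequently
\[
\|E'\|_{L^2(\T)}\le\sqrt{3N}\,\|E'\|_{L^2(B)}\ls N^{-1/2}.
\]

\emph{Step 4: The limit.} On $\T$ we have
\[
(\psi^a)'=g_0\big(i\tilde q\,\chi(\omega)+q\,\Xi(\omega)\big)+O(1/N),\qquad\Xi(\omega)=1-\frac{2-|\omega|^2}{2+|\omega|^2}\,\omega-\omega^2 .
\]
Put $\Upsilon=\re(\Xi\bar\chi)/|\chi|$, so that $|\Upsilon|\le3$. We combine Lemma \ref{lem_recip} with \eqref{gN} and the bound $|(\psi^a)'|\ls|1+\zeta|^{-2}$. This gives
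\[
\frac{\cK(f_N,\cdot)}{|g_N|}=\frac{\cK_0}{|g_0|}\,\Upsilon(\rho\zeta^N)+O\big(N^{-1}+|E'|\big).
\]
For each $N$ this function is bounded. Averaging over the fast phase, we obtain
\begin{equation}\label{limit}
\lim_{N\to\infty}\int_\T\frac{\cK(f_N,\cdot)}{|g_N|}=\int_\T\frac{\cK_0}{|g_0|}\,\Theta(|\rho|),\qquad\Theta(\lambda)=\frac1{2\pi}\int_0^{2\pi}\Upsilon(\lambda e^{ix})\,dx .
\end{equation}
The factor $\Theta$ is the effective surface tension of the corrugated boundary. It is continuous on $[0,1]$, by dominated convergence.

For $\omega=e^{ix}$ we have $\chi=\omega(1+2\cos x)$ and $\re(\Xi\bar\omega)=-\frac13$. Hence $\Upsilon=-\frac13\operatorname{sgn}(1+2\cos x)$, and
\[
\Theta(1)=-\tfrac19 .
\]
By the Fej\'er--Riesz theorem there are real polynomials $\rho_l$ with $|\rho_l|^2=1-\sin^{2l}(\theta/2)$ on $\T$. They vanish at $-1$, and $|\rho_l|\to1$ elsewhere on $\T$. Take $\rho=(1-1/l)\rho_l^4$. As $l\to\infty$, the right side of \eqref{limit} tends to $-\frac19\int_\T\cK_0/|g_0|<0$. We fix $l$ large, then $N$ large, and set $f_*=f_N$.
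\end{proof}

\section{Proof of main results}\label{sec_proofs}

\subsection{Classification and decay}

\begin{proof}[Proof of Theorem \ref{thm_class}]
The uniform bound and the convergence to $f_T$ follow from Theorem \ref{thm_shape}. The last assertion is Proposition \ref{prop_ordinary}.

Suppose that $f_T$ has no cusp. Then $|g|$ is bounded below on $\T\times[t_0,T)$, so the curvature and its derivatives are bounded. By Lemma \ref{lem_surf} and \eqref{surf}, the function $m$ has a limit in $C^\infty(\T)$ as $t\to T$. If $f_T$ were also injective on $\T$, we could restart the solution at time $T$ by Theorem \ref{thm_local}. The extension would be smooth across $T$, since \eqref{mom}--\eqref{surf} determine all time derivatives. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_decay}]
Let $T=\infty$. By Theorem \ref{thm_shape}, $\|f-\zeta\|_R\ls e^{-\lambda t}$. So the length $\ell(t)$ of $\Gamma(t)$ satisfies $0\le\ell-2\pi\ls e^{-\lambda t}$. Lemma \ref{lem_surf} shows that $c\circ f$ is bounded in every $H^k$, and in particular that $c\le C_1$.

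We may assume that $\bar c>0$. On $(0,C_1]$ we have $\xi''\gtrsim1$ and $\xi(x)-\sigma(\bar c)\simeq(x-\bar c)^2$. Therefore
\[
\mathcal{E}:=\int_\Gamma\xi(c)\,ds-2\pi\sigma(\bar c)\simeq\int_\Gamma(c-\bar c)^2ds+(\ell-2\pi).
\]
The mean of $c$ over $\Gamma$ is $2\pi\bar c/\ell$, so Poincar\'e's inequality gives $\mathcal{E}\ls\int_\Gamma\xi''(c)|\p_sc|^2ds+e^{-\lambda t}$. By \eqref{entropy}, we have $\dot{\mathcal{E}}+\lambda'\mathcal{E}\ls e^{-\lambda t}$ for some $\lambda'>0$. Thus $\mathcal{E}$ decays exponentially, and interpolation gives the decay in $H^k$.

Now suppose that $\|f(\cdot,0)-\zeta\|_{R_1}\le\delta$. Then $\|M(0)-1\|_{R_1}\ls\delta$. Since $\Phi_t(0)=0$, it follows from \eqref{transport} and \eqref{basic} that $|M_k(t)|\ls\delta R_1^{-k}$ for $k\ge1$. As long as $\|g-1\|_1\le\frac12$ we have $\|1/g\|_1\le2$, and \eqref{invert} gives $|F_k|\ls\delta R_1^{-k}$ for $k\ge1$. The area constraint then gives $|F_0-1|\ls\delta$, so $\|g-1\|_1\ls\delta$.

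For small $\delta$, continuity shows that $\|g-1\|_1\le\frac12$ on $[0,T)$. Then $\re g\ge\frac12$ on $\bar B$, which rules out both alternatives in Theorem \ref{thm_class}.
\end{proof}

\subsection{Formation of singularities}

\begin{proof}[Proof of Theorem \ref{thm_cusp}]
After rescaling time we may take $\sigma=1$. The area plays no role here and we do not normalize it. Let $f_*\in\cP_n$ be given by Proposition \ref{prop_neg}, and put $\alpha=-\int_\T\cK(f_*,\cdot)/|g_*|>0$.

\emph{Step 1: The vector field.} For $f\in\cP_n$ near $f_*$ put $\ep=\ep(f)=g(-1)$, and suppose that $\ep>0$. Since $g_*'(-1)=2$, the zero of $g$ near $-1$ is real and lies outside $\bar B$. Hence $|g|\simeq\ep+|1+\zeta|$ on $\bar B$. On this set of polynomials the vector field $X(f)=\int_\T v(f,\cdot)/|g|$ is smooth, and its integral curves solve \eqref{mom}.

We have $\cK(f,\cdot)=\cK(f_*,\cdot)+O(|f-f_*|)$ and $|\cK(f_*,\cdot)|\ls|1+\zeta|$. By dominated convergence, as $f\to f_*$,
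\begin{equation}\label{field}
|X(f)|\ls\log\frac1\ep,\qquad\ep(X(f))=-\alpha+o(1)+O\Big(|f-f_*|\log\frac1\ep\Big).
\end{equation}

\emph{Step 2: Solving backward in time.} For small $\delta>0$ let $f^\delta$ solve $\p_tf=X(f)$ for $t\le0$, with
\[
f^\delta(\cdot,0)=f_*+\delta\zeta-\delta^{1/3}\big(\zeta+\tfrac12\zeta^2\big).
\]
At $t=0$ we have $\ep=\delta$. As long as $-2\alpha\le\dot\ep\le-\alpha/2$, the first bound in \eqref{field} gives
\[
\delta+\tfrac\alpha2|t|\le\ep\le\delta+2\alpha|t|,\qquad|f^\delta-f_*|\ls\delta^{1/3}+\ep\log\frac1\ep .
\]
The last term in \eqref{field} is then $O\big(\delta^{1/3}\log\frac1\delta+\ep\log^2\frac1\ep\big)$. By continuity, these bounds persist on an interval $[-t_1,0]$ that does not depend on $\delta$.

Since $|\p_tf^\delta|\ls\log(1/|t|)$, a subsequence converges uniformly as $\delta\to0$. The limit $f$ solves $\p_tf=X(f)$ on $[-t_1,0)$. As $t\to0$ it satisfies
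\[
\ep\sim\alpha|t|,\qquad|f-f_*|\ls\ep\log\frac1\ep .
\]

\emph{Step 3: The curves are embedded.} On $\T$ we can write
\[
\im f=\big(\ep+A_1y+y^2A_2(y)\big)\sin\theta .
\]
By Proposition \ref{prop_neg}, $|A_1|\ls\ep\log\frac1\ep$, and $A_2\gtrsim1$ for small $y$. Since $A_1^2=o(\ep)$, the first factor is positive for small $y$ and small $|t|$. Also $\re f$ is a polynomial in $y$ that is strictly monotone for small $y$. Hence $f$ is injective on a fixed arc around $-1$.

The map $f_*$ is injective on $\T$ and is an immersion away from $-1$, and $f\to f_*$ in $C^1(\T)$. So after decreasing $t_1$, the map $f(\cdot,t)$ is injective on $\T$, and hence on $\bar B$, for $-t_1\le t<0$. By Proposition \ref{prop_equiv} it defines a solution of \eqref{drop} with $c=0$.

The limit curve $f_*(\T)$ is a Jordan curve with a single cusp, of order $5/2$. The curvature of $\Gamma(t)$ at $f(-1,t)$ is
\[
\frac1{|g|}\re\Big(1+\frac{\zeta g'}g\Big)=\frac1\ep-\frac{g'(-1)}{\ep^2}\sim-\frac2{\alpha^2t^2}.
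\]
A shift in time gives the first assertion.

\emph{Step 4: Self-contact.} For small $\delta$ in the subsequence, $f^\delta(\cdot,-t_1)$ is injective on $\bar B$. At $t=0$, however,
\[
\im f^\delta=\big(\delta-\delta^{1/3}y+y^2A(y)\big)\sin\theta .
\]
The first factor is positive at $y=0$ and negative at $y=\delta^{1/2}$, so two conjugate points of $\T$ have the same image. Thus there is a first time in $(-t_1,0]$ at which injectivity fails. Up to that time $|g|\gtrsim\delta$, so the curvature stays bounded.
\end{proof}

\appendix

\section{Local existence}\label{app}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Since $\Gamma(0)$ is analytic, its conformal map satisfies $\|f(\cdot,0)\|_{R_1}<\infty$ for some $R_1>1$. Then $\|M(0)\|_{R_1}<\infty$ by \eqref{basic}. Fix $R\in(1,R_1)$. Let $\mathcal{X}$ be the space of power series with finite norm $\|\cdot\|_R$, and let $\mathcal{X}^0$ be the subspace with real constant term.

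\emph{Step 1: Inverting the moment map.} The map $F\mapsto M$ is a bounded real-quadratic map from $\mathcal{X}$ to $\mathcal{X}^0$. Its derivative at the initial map is $\dot F\mapsto\cT_g\dot F+\cT_{(\zeta\dot F)'}F$. The first term is invertible on $\mathcal{X}$, and the second is compact by \eqref{basic}. So the derivative has index zero as a real-linear operator on $\mathcal{X}$.

By Lemma \ref{lem_linear} its kernel is $i\mathbb{R}F$, and hence its range is $\mathcal{X}^0$. By the inverse function theorem, $F\mapsto M$ is a diffeomorphism between neighborhoods of $F(\cdot,0)$ and $M(0)$ in $\mathcal{X}^0$.

\emph{Step 2: The iteration.} Consider the set of nonnegative $a\in C([0,t_1];L^2(\T))$ of norm at most $A=2\sigma(0)/\min_\T|g(\cdot,0)|$. Each such $a$ defines $G$ and a flow $\Phi_t$ of the disk $\{|\zeta|\le1/R_1\}$. Define $M(t)$ by $(h,M(t))_\T=(h\circ\Phi_t,M(0))_\T$. By \eqref{basic}, $M\in C^1([0,t_1];\mathcal{X}^0)$, with a bound depending only on the data, and $M$ solves the moment equations \eqref{mom}. Two inputs give moments that differ in $\mathcal{X}$ by at most $Ct_1\sup_t\|a^1-a^2\|_{L^2}$.

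For small $t_1$, Step 1 turns $M(t)$ into a map $f(\cdot,t)$ that is injective with $g\ne0$ on $\bar B$. With $w=|g|$ and $G$ given, \eqref{surf} is a linear parabolic equation whose drift is bounded in $L^2(\T)$. Its solution $m$ is nonnegative and bounded in $C_tL^2\cap L^2_tH^1$. In particular $\int_0^{t_1}\|m\|_{L^\infty}^2dt\ls t_1^{1/2}$. The output of the iteration is $\sigma(m/w)/w$, which lies in the same set as $a$.

For two inputs, the energy estimate gives
\[
\sup_t\|m^1-m^2\|_{L^2}^2\ls\int_0^{t_1}\Big(\|m^1\|_{L^\infty}^2\|a^1-a^2\|_{L^2}^2+\|m^1\|_{H^1}^2\|w^1-w^2\|_{C^1}^2\Big)dt\ls t_1^{1/2}\sup_t\|a^1-a^2\|_{L^2}^2 .
\]
Since $\sigma$ is Lipschitz, the iteration is a contraction for small $t_1$.

\emph{Step 3: Regularity and uniqueness.} The estimates in the proof of Lemma \ref{lem_surf}, justified by difference quotients in $\theta$, show that the fixed point satisfies $m\in C_tH^k$ for every $k$. Differentiating the equations in time shows that $(f,m)$ is smooth. By Proposition \ref{prop_equiv} it defines a solution of \eqref{drop}.

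Conversely, normalize any solution with these data, using the same initial conformal map. By \eqref{transport} and \eqref{invert}, $F(\cdot,t)$ is continuous in $\mathcal{X}^0$, so for short times it is given by the inverse in Step 1. Hence its function $a$ is the fixed point. Since the boundary stays analytic, this argument can be repeated from any later time, which gives a unique maximal solution.
\end{proof}

\end{document}
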